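# The digits of π and of L-values, a subspace theorem for logarithms, and Benford's law for the 3x+1 problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every integer base, the expansions of π, of log 2, of L(1,χ) for real χ, and of every nonzero central value L(E,1) have superlinear block complexity. In particular, no finite automaton generates them. The proof rests on a new approximation theorem, which also gives an analogue of the Schmidt–Schlickewei subspace theorem for linear forms in logarithms. As an application, the 3x+1 orbit of almost every seed obeys Benford's law, with a square-root error term, for the whole of its expected length.

## 1. Introduction

Kontorovich and Miller [KM] studied the digits of values of L-functions and of 3x+1 iterates. Their theorems are statements on average. Their Diophantine input is Baker's bound for linear forms in logarithms, from which they deduce that $\log_{10}2$ has irrationality type at most $2.4\cdot10^{602}$. We replace this input by a theorem of Roth–Schmidt strength, and use it to study the digits of individual L-values and of individual orbits.

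Throughout, $\|x\|$ is the distance to the nearest integer and $|\mathbf x|$ is the maximum norm.

### 1.1. Digits of periods and L-values

Let $\mathcal P$ be the set of real numbers $\omega(z)$, where $G$ is a semi-abelian variety over $\mathbb Q$, $\omega$ is an invariant 1-form defined over $\mathbb Q$, and $z\in\operatorname{Lie}G(\mathbb C)$ satisfies $\exp z\in G(\mathbb Q)$. Taking products of groups shows that $\mathcal P$ is a $\mathbb Q$-vector space. It contains:

- $\pi$, $\log r$ and $\arctan r$, for rational $r>0$;
- $L(1,\chi)$ for every real nonprincipal character $\chi$, by the class number formula;
- $L(E,1)$ for every elliptic curve $E/\mathbb Q$, since by modularity this is a rational multiple of the real period.

Let $p(\xi,B,\ell)$ be the number of distinct blocks of length $\ell$ in the base-$B$ expansion of $\xi$.

**Theorem 1.** *For every nonzero $\xi\in\mathcal P$ and every integer $B\ge2$,*
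$$\lim_{\ell\to\infty}p(\xi,B,\ell)/\ell=\infty .$$
*In particular, the base-$B$ expansion of $\xi$ is not generated by a finite automaton.*

The last assertion follows because automatic sequences have complexity $O(\ell)$ (Cobham; see [AS]).

Adamczewski and Bugeaud [AB] proved the corresponding theorem for algebraic irrationals. For $\pi$ and $\log2$ it has been a well-known open problem. The recent theorems that these numbers have irrationality exponent 2 [OA, X1] give only linear bounds, such as $\liminf p/\ell\ge8/7$, through the work of Bugeaud and Kim [BK]. The Ridout theorems for $\pi$ in [X2, X3] exclude long runs of one digit, but not general repetitions.

### 1.2. A subspace theorem for logarithms

For a nonzero integer $D$, let $\mathcal L_D\subset\mathcal P$ be the $\mathbb Q$-span of the real $z$ for which $\cosh(z\sqrt D)$ and $\sinh(z\sqrt D)/\sqrt D$ are rational. Thus $\mathcal L_1$ is spanned by the logarithms of the primes, $\pi\in\mathcal L_{-1}$, and $L(1,\chi_D)\in\mathcal L_D$. Nonzero elements of $\mathcal L_D$ are irrational.

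**Theorem 2.** *Let $\lambda_1,\dots,\lambda_n\in\mathcal L_D$ be not all zero. Let $S$ be a finite set of places of $\mathbb Q$ containing $\infty$. For each $v\in S$, let $M_{v,1},\dots,M_{v,n}$ be independent rational linear forms in $n$ variables. For every $\varepsilon>0$, all but finitely many solutions $\mathbf x\in\mathbb Z^n\setminus\{0\}$ of*
$$\|\lambda_1x_1+\dots+\lambda_nx_n\|\prod_{v\in S}\prod_{j=1}^n|M_{v,j}(\mathbf x)|_v\le|\mathbf x|^{-\varepsilon}$$
*lie in finitely many proper subspaces of $\mathbb Q^n$.*

Write $[x]$ for the largest divisor of $x$ coprime to the primes in $S$, with $[0]=1$.

**Corollary 3.** *There is $c>0$ such that, for all $\mathbf x\in\mathbb Z^n$ with $\sum\lambda_jx_j\ne0$,*
$$\|\lambda_1x_1+\dots+\lambda_nx_n\|\ge\frac{c}{[x_1]\cdots[x_n]\,|\mathbf x|^{\varepsilon}}.$$

Building on [OA], Chudnovsky [C1, C2] recently obtained the best possible exponent for linear forms in logarithms of rational numbers. To our knowledge, the product form with primes and the subspace theorem are new for $n\ge2$. One special case is that an irrational quotient of logarithms of rationals has type at most 2. This needs only the bound in terms of $|\mathbf x|$, and we do not claim it as new.

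### 1.3. Benford's law along 3x+1 orbits

Let $T(x)=x/2$ for even $x$ and $T(x)=(3x+1)/2$ for odd $x$. Let $M_B(x)\in[1,B)$ be the base-$B$ mantissa. Kontorovich and Miller expected the iterates of a generic seed to be Benford. Lagarias and Soundararajan [LS] proved this for the first $N\le\log_2x$ iterates, with discrepancy $O(N^{-1/36})$. The conjectured length of a typical orbit is asymptotic to
$$N(x)=2\log x/\log(4/3).$$

**Theorem 4.** *Fix an integer $B\ge2$ and $\varepsilon,A>0$. For all but $O(X(\log X)^{-A})$ positive integers $x\le X$, we have*
$$\Big|\#\{0\le k<N:\ T^k(x)\equiv\iota\ (\mathrm{mod}\ 2),\ M_B(T^k(x))\le s\}-\tfrac N2\log_Bs\Big|\le(\log x)^{1/2+\varepsilon}$$
*simultaneously for all $N\le N(x)$, $s\in[1,B]$ and $\iota\in\{0,1\}$.*

The odd iterates are those studied in [KM]. The exponent $1/2$ cannot be lowered, since already the number of odd iterates fluctuates on this scale. The proof follows the orbit down to size $\exp\sqrt{\log x}$. For results on the descent itself, see [Ta, In, Ma].

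### 1.4. Method and limitations

The basic framework comes from OpenAI's proof that $\pi$ has irrationality exponent 2 [OA]. It consists of one variable for each approximation, widely separated weights, a nonvanishing statement proved through an inequality for curves, and truncated logarithms. Section 3 adapts the nonvanishing argument to semi-abelian varieties, using ideas that go back to [Ph, Fa, EKL].

There are two main new steps. In Section 4 we group the interpolation points into a hierarchy of clusters at each place of $S$, and impose a different order of vanishing at each level. This produces product inequalities. In Section 5 we use many occurrences of one block of digits, where [AB] uses two. This compensates for the dimension of $G$ and the growth of its exponential map.

Our results are ineffective. We do not prove that $\log_B2$ has type 1, nor the conjecture of [KM] that $\zeta(\frac12+it)$ is Benford as $t$ varies.

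## 2. Semi-abelian varieties

Let $G/\mathbb Q$ be semi-abelian of dimension $k\ge1$, and identify $\operatorname{Lie}G(\mathbb C)$ with $\mathbb C^k$. Call $(G,\omega)$ *reduced* if $\omega$ vanishes on no algebraic subgroup of positive dimension. If $\omega\ne0$, the largest connected subgroup on which it vanishes is unique, hence defined over $\mathbb Q$. Passing to the quotient gives a reduced pair and preserves the numbers $\omega(z)$. From now on the pair is reduced.

**Growth.** There is an embedding $G\subset\mathbb P^M$ over $\mathbb Q$ such that translation extends to an action on the closure $\overline G$. The exponential map is given by entire functions $\Theta=(\Theta_0,\dots,\Theta_M)$. For fixed $g_1,\dots,g_n\in G(\mathbb Q)$ and all $\gamma\in\mathbb Z^n$,
$$\big|\log|\Theta(z)|\big|\ll1+|z|^\rho,\qquad h\Big(\sum\gamma_jg_j\Big)\ll1+|\gamma|^\rho,\tag{2.1}$$
where $h$ is the logarithmic height and $\rho=2$. This is Serre's compactification [Se; BW, Ch. 6]. If the toric part is not split, take the product of the conjugates of Serre's embedding over a splitting field, which descends to $\mathbb Q$. Put $d=\deg\overline G$.

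For the torus $x^2-Dy^2=1$ we may take $\rho=1$, with $\omega=dz$ and
$$\Theta(z)=\big(1,\ \cosh(z\sqrt D),\ \sinh(z\sqrt D)/\sqrt D\big).$$

**Local expansions.** Choose local parameters $\tau=(\tau_1,\dots,\tau_k)$ at $0$ defined over $\mathbb Q$. Let $t(\tau)$ be the logarithm of the point with parameters $\tau$. By Eisenstein's theorem, after rescaling $\tau$, this point has homogeneous coordinates in $\mathbb Z[[\tau]]$, and $\omega\in\sum_l\mathbb Z[[\tau]]\,d\tau_l$. Euler's identity then gives
$$\omega(t(\tau))=\sum_{s\ge1}h_s(\tau)/s,\qquad h_s\in\mathbb Z[\tau]\text{ homogeneous of degree }s.\tag{2.2}$$

Addition on $G$ is described by finitely many tuples of bihomogeneous integer polynomials. For $g\in G(\mathbb Q)$, use a tuple that is defined at $(g,0)$. It gives convergent homogeneous coordinates $A_g(\tau)$ for $g+\exp t(\tau)$, with
$$A_g(\tau)\in\mathbb Z[[\tau]]^{M+1},\qquad A_g(0)\ne0,\qquad\log|A_g(0)|\ll1+h(g).\tag{2.3}$$

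**Non-exactness.** Let $\varphi:C\to G$ be a morphism from a smooth irreducible curve. If $\varphi^*\omega=dX$ for a rational function $X$, then $X$ and $\varphi$ are constant.

Indeed, since $G$ is semi-abelian, $\varphi^*\omega$ has at most simple poles on the completion of $C$. Hence $X$ has no poles, and $\varphi^*\omega=0$. Then $\omega$ vanishes on the connected subgroup generated by $\varphi(C)-\varphi(C)$, which must be trivial.

## 3. A zero estimate

Fix positive integers $m,K,\kappa,w_0,w_1,\dots,w_m$. Put $N=k+m$ and $\langle\alpha\rangle=\sum_{i=1}^mw_i\alpha_i$. For $H$ a multiple of $w_0$, let $\mathcal R_H$ be the space of polynomials
$$F=\sum_{\langle\alpha\rangle\le H}F_\alpha X_1^{\alpha_1}\cdots X_m^{\alpha_m},$$
where each $F_\alpha$ is a complex form of degree $H/w_0$ restricted to $\overline G$.

At a point $(g,c)\in G\times\mathbb A^m$ use the local coordinates
$$(t,u)\longmapsto\big(g+\exp t,\ (c_i+\omega(t)+u_i)_{i\le m}\big).$$
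Give each $t_l$ weight $\kappa$ and $u_i$ weight $w_i$. The *order* of $F$ at the point is the least weight of a monomial in its Taylor series. Define
$$b_*=\left(\binom Nk\frac{d\,\kappa^k}{K\,w_0^k}\right)^{1/N}.$$

**Lemma 5.** *Assume $\frac12\le b_*\le1$ and $w_0>4N^3d\kappa$. There is $\Omega=\Omega(G,\omega,m,\kappa)$ with the following property. Suppose $w_1\ge\Omega$ and $w_{i+1}\ge\Omega w_i$ for $1\le i<m$. Take $K$ points of $G\times\mathbb A^m$ whose $X_i$-coordinates are pairwise distinct for each $i$. If a nonzero $F\in\mathcal R_H$ has order at least $bH$ at all of them, then $b\le\frac N{N-1}b_*$.*

*Proof.* Call the points centres. Put $b_0=(1-N^{-2})b_*$ and $\epsilon=1/(4N^3)$, so that $b_0+N\epsilon<b_*$. For an irreducible curve $C\subset G\times\mathbb A^m$ with smooth projective model $\tilde C$, define
$$\deg C=\frac{\deg\mathcal O_{\overline G}(1)|_{\tilde C}}{w_0}+\sum_{x\in\tilde C}\max_i\Big(0,\frac{-\operatorname{ord}_xX_i}{w_i}\Big),$$
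$$\operatorname{mult}C=\sum_{x\text{ above a centre}}\ \min_{l,i}\Big(\frac{\operatorname{ord}_xt_l}\kappa,\frac{\operatorname{ord}_xu_i}{w_i}\Big).$$
We first prove that
$$b_0\operatorname{mult}C\le\deg C.\tag{3.1}$$
Suppose that $C$ violates this inequality.

*Step 1: a polynomial vanishing along $C$.* As $T\to\infty$ through multiples of $w_0$,
$$\dim\mathcal R_T\sim\frac{K(b_*T)^N}{N!\,\kappa^kw_1\cdots w_m}.$$
Counting conditions, we find for large $T$ a nonzero $f\in\mathcal R_T$ of order at least $(b_0+N\epsilon)T$ at every centre.

The fields $\partial/\partial t_l$ and $\partial/\partial u_i$ are commuting invariant vector fields on $G\times\mathbb A^m$. They are dual to the forms
$$dt_1,\dots,dt_k,\ \varpi_1,\dots,\varpi_m,\qquad\varpi_i=dX_i-\omega.\tag{3.2}$$
They extend to $\overline G\times\mathbb A^m$ and do not raise the weighted degree in $X$. Write $D^\beta$ for their monomials, weighted like the variables, and apply them to $f$ in local trivialisations.

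Every $D^\beta f$ with $\beta$ of weight at most $N\epsilon T$ vanishes on $C$. Otherwise take a minimal counterexample $\beta$. By the Leibniz rule, the local expressions $D^\beta f|_C$ glue to a nonzero rational section of $\mathcal O(T/w_0)|_{\tilde C}$. This section has at most $T\deg C$ zeros. But it has at least $b_0T\operatorname{mult}C$ zeros above the centres, a contradiction.

For $0\le j\le N$, let $I_j$ be the ideal sheaf on $G\times\mathbb A^m$ generated by the $D^\beta f$ with $\beta$ of weight at most $j\epsilon T$. Choose nested components of the sets $V(I_j)$ containing $C$. Two consecutive ones have the same dimension. So there is a proper irreducible subvariety $Z\supset C$ that is a component of both $V(I_j)$ and $V(I_{j+1})$. Let $r$ be its codimension, and let $\ell$ be the length of $\mathcal O/I_j$, where $\mathcal O$ is the local ring along $Z$.

*Step 2: two bounds for $\ell$.* Call a subset $\mathcal B$ of (3.2) a *basis* if it restricts to a basis of the differentials of $\mathbb C(Z)$. Put $w(\mathcal B)=\prod_{\varpi_i\notin\mathcal B}w_i$. Let $\mathcal B_0$ be the basis chosen greedily in the order (3.2). We claim that for every basis $\mathcal B$,
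$$T^r/w(\mathcal B)\ll\ell\ll T^r/w(\mathcal B_0),\tag{3.3}$$
with constants depending only on $G,\omega,m,\kappa$.

For the lower bound, the $r$ fields dual to the forms outside $\mathcal B$ are transverse to $Z$. Taylor expansion along them gives a local homomorphism $\mathcal O\to\mathbb C(Z)[[s_1,\dots,s_r]]$. It is an isomorphism on residue fields and on cotangent spaces, so it maps onto every Artinian quotient. Since $Z\subset V(I_{j+1})$, the image of $I_j$ involves only monomials of weight greater than $\epsilon T$. Counting the other monomials gives the bound.

For the upper bound, cover $G$ by finitely many fixed affine charts $U$ on which $\mathcal O(1)$ is trivial and the fields are polynomial. The generators of $I_j$ have degree $O(T)$ in the coordinates of $U$, and weighted degree at most $T$ in $X$. Some coordinates of $U$, together with the $X_i$ for which $\varpi_i\in\mathcal B_0$, form a transcendence basis of $\mathbb C(Z)$.

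Pass to the geometric generic fibre over these coordinates. It is smooth, of dimension $r$ and bounded degree, and on it $I_j$ has an isolated zero $x$ of length $\ell$. For each remaining $X_i$, substitute $X_i=x_i+Y_i^{w_i}$. This multiplies the length by $w(\mathcal B_0)$, and all the equations now have ordinary degree $O(T)$. Bézout's inequality, applied to $r$ generic linear combinations of them, gives $\ell\,w(\mathcal B_0)\ll T^r$. This proves (3.3).

*Step 3: the shape of $Z$.* Suppose that all the $\varpi_i$ lie in $\mathcal B_0$. Then $Z=Z_0\times\mathbb A^m$ for some $Z_0\subset G$. As the fields $\partial/\partial X_i$ are tangent to $Z$, each coefficient $f_\alpha$ vanishes on $Z_0$ with multiplicity greater than $\epsilon T/\kappa>dT/w_0$. But the divisor of a nonzero $f_\alpha$ has degree $dT/w_0$. So $f=0$, a contradiction.

Hence some $\varpi_i$ is not in $\mathcal B_0$. On $Z$ it is a combination of earlier members of $\mathcal B_0$. If it were nonzero on $Z$, exchanging it with one of these would give a basis $\mathcal B$ with $w(\mathcal B)\le w(\mathcal B_0)/\Omega$. For large $\Omega$ this contradicts (3.3).

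Thus $X_i-\omega(t)$ is locally constant on the smooth locus of $Z$. By continuity it is constant on every local branch of $Z$, so $dX_i=\omega$ on $C$. By non-exactness, both $X_i$ and the projection to $G$ are constant on $C$. Therefore $C$ meets only one centre $(g,c)$, and $t=0$ along it. Choose a coordinate $X_h$ that is nonconstant on $C$. Comparing the zeros and poles of $X_h-c_h$ gives $\operatorname{mult}C\le\deg C$. Since $b_0<1$, this is a contradiction, and (3.1) is proved.

*Step 4: intersection theory.* Let $W$ be a common multiple of $\kappa,w_1,\dots,w_m$. Embed $\mathbb A^m$ by the monomials of weight at most $W$. Its closure $\mathbb T$ has degree $W^m/(w_1\cdots w_m)$. Take the normalised blow-up of $\overline G\times\mathbb T$ along the ideals $(t_l^{W/\kappa},u_i^{W/w_i})_{l,i}$ at the centres. Let $\mathcal E$ be the exceptional divisor divided by $W$. Let $\mathcal A=\mathcal A_0/w_0+\mathcal A_1/W$, where $\mathcal A_0,\mathcal A_1$ are the pulled-back hyperplane classes. Mixed intersections of $\mathcal A$ and $\mathcal E$ vanish, and
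$$-(-\mathcal E)^N=\frac K{\kappa^kw_1\cdots w_m},\qquad\mathcal A^N=\frac{Kb_*^N}{\kappa^kw_1\cdots w_m}.$$

The class $\mathcal A-b_0\mathcal E$ is nef. On the strict transform of a curve $C\subset G\times\mathbb A^m$ its degree is $\deg C-b_0\operatorname{mult}C\ge0$. Curves over the boundary miss $\mathcal E$, and $-\mathcal E$ is positive on curves contracted to a centre.

The class $\mathcal A-b\mathcal E$ is effective. Indeed, along every prime divisor, the degree bound on $F$ limits its pole to $H/W$ times the hyperplane at infinity of $\mathbb T$, and the order bound makes it vanish along $bH\mathcal E$.

By Kleiman's theorem [La, §1.4], $(\mathcal A-b\mathcal E)(\mathcal A-b_0\mathcal E)^{N-1}\ge0$. This says $bb_0^{N-1}\le b_*^N$. Since $b_0^{N-1}\ge(1-1/N)b_*^{N-1}$, the lemma follows. ∎

## 4. The approximation theorem

Put $\sigma=k\rho$, so that $\sigma=1$ for the tori $x^2-Dy^2=1$. Let $z_1,\dots,z_n\in\mathbb C^k$ satisfy $\exp z_j\in G(\mathbb Q)$, and put $\boldsymbol\lambda=(\omega(z_j))_{j\le n}$. No independence is assumed.

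Let $S\ni\infty$ be a finite set of places. For each $v\in S$, let $\mathbf r_{v,1},\dots,\mathbf r_{v,n}\in\mathbb Z^n$ be linearly independent. For $y=(y_0,\mathbf y)\in\mathbb Z\times\mathbb Z^n$, primes $p\in S$ and $1\le j\le n$, put
$$a_{v,0}(y)=y_0,\qquad a_{\infty,j}(y)=(\mathbf y-y_0\boldsymbol\lambda)\cdot\mathbf r_{\infty,j},\qquad a_{p,j}(y)=\mathbf y\cdot\mathbf r_{p,j}.$$

**Theorem 6.** *Let $E_{v,j}$ ($v\in S$, $0\le j\le n$) be real numbers such that*

- *$\max_jE_{v,j}\ge0$ for every $v\in S$;*
- *$E_{p,0}=\min_jE_{p,j}$ for every prime $p\in S$;*
- *$\sum_{v\in S}(\sigma E_{v,0}+E_{v,1}+\dots+E_{v,n})<0$.*

*Suppose that, along a sequence $Q\to\infty$, there are integer vectors $y=y(Q)$ with $y_0\ne0$ and*
$$|a_{v,j}(y)|_v\le Q^{E_{v,j}+o(1)}\quad\text{for all }v,j.$$
*Then there is a nonzero $\gamma\in\mathbb Z^n$ such that $\mathbf y\cdot\gamma=0$ for infinitely many $Q$.*

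*Proof.* Suppose not. Increase all the $E_{v,j}$ by the same small amount. We may then drop the $o(1)$ and assume that $\log Q$ is an integer.

*Step 1: parameters.* Put $\sigma_0=\sigma$ and $\sigma_j=1$ for $j\ge1$. Set
$$\delta=-\sum_{v,j}\sigma_jE_{v,j}>0,\qquad\bar E=\max|E_{v,j}|,\qquad E_*=-\sum_v\min_jE_{v,j}\ge\frac\delta{\sigma+n}.$$
For $\eta>0$ put $\theta=1-(\sigma+n)\eta$ and $b=\theta+\eta\delta/(2E_*)$. Fix $\eta$ so small that
$$\tfrac12<\theta<e^{-(\sigma+n)\eta}<b<1.$$

Let $m$ be large, and put
$$R=\lfloor e^{\eta m}m^{-k-2}\rfloor,\qquad K=R^n,\qquad\kappa=m^2,\qquad w_0=mR^\rho.$$
Then $b_*\to e^{-(\sigma+n)\eta}$ as $m\to\infty$. So for large $m$, Lemma 5 applies and $b>\frac N{N-1}b_*$.

Fix $n_0\ge1$ such that, for every $v$, the lattice spanned by the $\mathbf r_{v,j}$ contains $n_0\mathbb Z^n$. Let $\Gamma=n_0\{0,\dots,R-1\}^n$. Choose terms $y^{(1)},\dots,y^{(m)}$ of the sequence, with $w_i=\log Q_i$, such that:

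- $w_1\ge m^2$, and the $w_i$ are separated as in Lemma 5;
- each map $\gamma\mapsto\mathbf y^{(i)}\cdot\gamma$ is injective on $\Gamma$.

Finally let $H$ be a multiple of $w_0$, large in terms of everything else, and put $L=H/w_0$. Implied constants below do not depend on $m$, the $w_i$ or $H$. Note that $LR^\rho=H/m$.

*Step 2: clusters.* For $\gamma\in\Gamma$ put $z_\gamma=\sum\gamma_jz_j$. Write $\gamma=\sum_{j\ge1}\gamma_{v,j}\mathbf r_{v,j}$, with integers $\gamma_{v,j}=O(R)$. At the infinite place also put $\gamma_{\infty,0}=\omega(z)$, where $z\in\mathbb C^k$ is a variable.

Fix $v$. List $0,\dots,n$ as $j_0,\dots,j_n$ so that the numbers $E_l:=E_{v,j_l}$ are non-increasing, with $j_n=0$ if $v$ is finite. Define
$$X_i^{[l]}=\sum_{r<l}\gamma_{v,j_r}a_{v,j_r}(y^{(i)}),\qquad s_l=\sum_{r<l}\sigma_{j_r},\qquad\theta_l=1-s_l\eta.$$
Then $X^{[0]}=0$ and $|X_i^{[l+1]}-X_i^{[l]}|_v\ll Re^{E_lw_i}$, provided $|z|\ll R$. The chain ends at
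$$X_i^{[n]}=\mathbf y^{(i)}\cdot\gamma\quad\text{if }v=p,$$
$$X_i^{[n+1]}=\mathbf y^{(i)}\cdot\gamma+y_0^{(i)}\omega(t)\quad\text{if }v=\infty\text{ and }z=z_\gamma+t.$$

Call a level $l\in\{1,\dots,n\}$ *analytic* if $0\in\{j_0,\dots,j_{l-1}\}$. This can happen only for $v=\infty$. As $\gamma$ varies, a non-analytic level has $O(R^l)$ distinct points $X^{[l]}$. An analytic level has $O(R^{l-1})$ distinct functions $X^{[l]}(z)$.

*Step 3: the auxiliary polynomial.* Let the monomials $x^\mu$ form a basis of the forms of degree $L$ on $\overline G$. There are $\asymp L^k$ of them. Write $\partial_\beta=\frac1{\beta!}(\partial/\partial X)^\beta$. Choose $R'=O(R)$ with $|z_\gamma|+1\le R'$ on $\Gamma$.

We claim that there is a nonzero $P=\sum_\mu x^\mu P_\mu(X)\in\mathcal R_H$, with integer coefficients of size at most $e^{H/m}$, such that for all $v$, $\gamma$, $1\le l\le n$ and $\langle\beta\rangle<\theta_lH$,
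$$|\partial_\beta P_\mu(X^{[l]})|\le e^{-(2\bar E+1)H}\quad\text{for all }\mu,\text{ at non-analytic levels},\tag{4.1}$$
$$\sup_{|z|\le R'}|\partial_\beta P(\Theta(z),X^{[l]}(z))|\le e^{-(2\bar E+1)H}\quad\text{at analytic levels}.\tag{4.2}$$
These are ordinary absolute values. For finite $v$ the numbers in (4.1) are integers, so they vanish.

In ordinary absolute value, $|X_i^{[l]}|\ll Re^{\bar Ew_i}$. So for coefficients of the stated size, all these quantities are at most $e^{O(H)}$, even on $|z|\le2R'$. By Cauchy's inequality, (4.2) holds once the Taylor coefficients in $z/2R'$ of degree at most $CH$ are smaller than $e^{-CH}$, for a suitable constant $C$. There are $O(H^k)$ such coefficients.

Let $\nu(H)=\#\{\alpha:\langle\alpha\rangle\le H\}$. Then $\nu(H)\sim H^m/(m!\,w_1\cdots w_m)$, so $\nu(\theta_lH)\le2e^{-s_l\eta m}\nu(H)$. The number of unknowns is $U\asymp L^k\nu(H)$. Since $H^k=m^kR^\sigma L^k$, a level of either kind involves
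$$\ll m^kR^{s_l}L^k\nu(\theta_lH)\ll m^k(Re^{-\eta m})^{s_l}U\ll U/m^2$$
real linear forms in the unknowns.

There are at least $e^{UH/m}$ integer vectors with entries in $[0,e^{H/m}]$. To the required precision, the values of the forms fall into $e^{O(UH/m^2)}$ boxes. For large $m$ two vectors share a box, and their difference gives $P$.

*Step 4: the estimate at one place.* For a polynomial $\Phi(X)$ of weighted degree at most $H$, put
$$|\Phi|_{x,E}=\max_\beta|\partial_\beta\Phi(x)|_v\,e^{E\langle\beta\rangle}.$$
The ordinary degree of $\Phi$ is at most $H/m^2$, and $\log R\le m$. So Taylor's formula gives
$$|\Phi|_{x',E}\le e^{O(H/m)}|\Phi|_{x,E}\quad\text{if }|x_i'-x_i|_v\ll Re^{Ew_i}\text{ for all }i.\tag{4.3}$$

Take $\Phi=P_\mu$ if $v$ is finite, and $\Phi=P(\Theta(z),\cdot)$ with $|z|\le R'$ if $v=\infty$. Define $Y_0=E_0$ and $Y_l=Y_{l-1}-\theta_l(E_{l-1}-E_l)$. Then $Y_l\ge E_l\ge-\bar E$. We claim that
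$$|\Phi|_{X^{[l]},E_l}\le e^{Y_lH+O(H/m)}\qquad(0\le l\le n).\tag{4.4}$$

For $l=0$ this follows from $E_0\ge0$, the size of the coefficients, and (2.1). Assume it for $l-1$. By (4.3), the same bound holds for $|\Phi|_{X^{[l]},E_{l-1}}$. Now replace $E_{l-1}$ by $E_l$. The terms with $\langle\beta\rangle\ge\theta_lH$ are multiplied by at most $e^{-\theta_l(E_{l-1}-E_l)H}$. The other terms are at most $e^{-\bar EH+O(H/m)}$, by (4.1) and (4.2). This proves (4.4).

Summation by parts gives
$$Y_n=\eta\sum_j\sigma_jE_{v,j}+\theta E_n.\tag{4.5}$$

*Step 5: vanishing.* Fix $\gamma\in\Gamma$, put $g=\exp z_\gamma\in G(\mathbb Q)$, and consider
$$\Psi(\tau,u)=P\Big(A_g(\tau),\ \big(\mathbf y^{(i)}\cdot\gamma+y_0^{(i)}\omega(t(\tau))+u_i\big)_{i\le m}\Big).$$
Give each $\tau_l$ weight $\kappa$. We show that $\Psi$ has order at least $bH$. Otherwise, let $\phi\ne0$ be the coefficient of a monomial $\tau^su^\beta$ of least weight. Then $\langle\beta\rangle<bH$, and $\tau^s$ has degree less than $H/m^2$.

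In the $i$th variable, truncate the series (2.2) after degree $\lfloor w_i/\kappa\rfloor$. This changes $u_i$ by terms of strictly greater weight, so it does not change $\phi$. Put
$$\Delta=\prod_{i=1}^m\operatorname{lcm}(1,\dots,\lfloor w_i/\kappa\rfloor)^{\lfloor H/w_i\rfloor}\le3^{H/m}.$$
By (2.2) and (2.3), $\Delta\phi$ is an integer linear combination of the integers
$$\partial_\alpha P_\mu\big((\mathbf y^{(i)}\cdot\gamma)_i\big)\prod_i(y_0^{(i)})^{\alpha_i-\beta_i},\qquad\alpha\ge\beta.$$
At a finite place $v\in S$ we have $|y_0^{(i)}|_v\le e^{E_nw_i}$. So (4.4) gives
$$\log|\Delta\phi|_v\le Y_nH-E_n\langle\beta\rangle+O(H/m).\tag{4.6}$$

The same bound holds at $v=\infty$. To see this, return to the untruncated series. The tuples $A_g(\tau)$ and $\Theta(z_\gamma+t(\tau))$ differ by an analytic unit. By (2.1) and (2.3), the $L$th power of this unit has size at most $e^{O(H/m)}$ at $\tau=0$, and only this value affects a coefficient of least weight. Now apply (4.4), then (4.3) to reach $X^{[n+1]}$, and then Cauchy's inequality on a fixed small polydisc in $\tau$.

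Since $\Delta\phi$ is a nonzero integer, $\sum_{v\in S}\log|\Delta\phi|_v\ge0$. Summing (4.6) and using (4.5), we get
$$0\le-\eta\delta H+E_*(\langle\beta\rangle-\theta H)+O(H/m)\le-\tfrac12\eta\delta H+O(H/m).$$
This is false for large $m$. So $\Psi$ has order at least $bH$.

Finally, divide each coordinate $X_i$ by $y_0^{(i)}$. Then $P$ has order at least $bH$, in the sense of Section 3, at $K$ points whose $X_i$-coordinates are pairwise distinct. This contradicts Lemma 5. ∎

## 5. Proof of Theorem 1

We may assume that $\xi=\omega(z)>0$, with $(G,\omega)$ reduced. Put $n=\sigma+1$ and $c=1/(4\sigma)$. Let $S$ consist of $\infty$ and the primes dividing $B$. Define $e_v$ by $|B|_v=B^{e_v}$. Then $e_\infty=1$, $e_p<0$ and $\sum_ve_v=0$. We use Theorem 6 with all $z_j=z$, and with the standard basis at every place.

Suppose that $p(\xi,B,\ell)\le C\ell$ for infinitely many $\ell$, and put $Q=B^\ell$. By the pigeonhole principle, some block of length $\ell$ occurs at $n$ positions $0\le a_1<\dots<a_n\le nC\ell$. With $\beta=\{B^{a_1}\xi\}$, this gives
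$$|\{B^{a_j}\xi\}-\beta|\le1/Q\qquad(1\le j\le n).\tag{5.1}$$
Pass to a subsequence on which $a_j/\ell\to\alpha_j$.

We first show that, for large $Q$,
$$\|q\beta\|>Q^{-1/2}\qquad\text{for all }1\le q\le Q^c.\tag{5.2}$$
Suppose this fails infinitely often. Take $y_0=qB^{a_1}$, and let $y_1$ be the integer nearest to $y_0\xi$. Apply the case $n=1$ of Theorem 6 with
$$E_{\infty,0}=\alpha_1+c,\qquad E_{\infty,1}=-\tfrac12,\qquad E_{p,0}=\alpha_1e_p,\qquad E_{p,1}=0.$$
The weighted sum is $\sigma c-\frac12<0$. So $y_1=0$ infinitely often, which is absurd. This proves (5.2).

It follows that every gap $a_{j+1}-a_j$ tends to infinity. Indeed, a gap equal to a fixed $h$ would give $\|(B^h-1)\beta\|\ll1/Q$ by (5.1).

By Dirichlet's theorem, choose $1\le q\le Q^c$ with $\|q\beta\|\le Q^{-c}$. By (5.1) and (5.2), there are integers $P_j$ with
$$qB^{a_j}\xi=P_j+\epsilon_j,\qquad Q^{-1/2}<|\epsilon_1|\le Q^{-c},\qquad\epsilon_j=\epsilon_1+O(Q^{c-1}).$$
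In particular $\epsilon_j/\epsilon_1\to1$. Put $y_0=qB^{a_n}$ and $y_j=B^{a_n-a_j}P_j$. The hypotheses of Theorem 6 hold with
$$E_{\infty,0}=\alpha_n+c,\quad E_{\infty,j}=\alpha_n-\alpha_j-c,\quad E_{p,0}=\alpha_ne_p,\quad E_{p,j}=(\alpha_n-\alpha_j)e_p,$$
because the weighted sum is $(\sigma-n)c<0$. So for some fixed nonzero $\gamma\in\mathbb Z^n$, infinitely often,
$$0=B^{-a_n}\,\mathbf y\cdot\gamma=q\xi\sum_j\gamma_j-\sum_j\gamma_j\epsilon_jB^{-a_j}.$$
The last sum tends to zero. Hence $\sum\gamma_j=0$, and the last sum vanishes. But its first nonzero term dominates all the others, since $\epsilon_j/\epsilon_1\to1$ and the gaps tend to infinity. This contradiction proves Theorem 1. ∎

## 6. Proof of Theorem 2 and Corollary 3

We dualise Theorem 6 by a slope argument in the style of [FW]. We also use the classical subspace theorem [Sc]. It states that, given $r\ge2$ independent rational linear forms $L_{v,j}$ in $r$ variables for each $v\in S$, the integer solutions of $\prod_{v,j}|L_{v,j}(y)|_v\le|y|^{-\varepsilon}$ lie in finitely many proper subspaces.

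Suppose that Theorem 2 fails. Then there is a sequence of solutions $\mathbf x$, with $Q=|\mathbf x|\to\infty$, that has only finitely many terms in each proper subspace. Let $-x_0$ be the integer nearest to $\sum\lambda_jx_j$, and put $x=(x_0,\mathbf x)$. Define
$$\ell_{\infty,0}=x_0+\sum\lambda_jx_j,\qquad\ell_{p,0}=x_0,\qquad\ell_{v,j}=M_{v,j}\quad(j\ge1).$$
The numbers $M_{v,j}(\mathbf x)$ are nonzero rationals with bounded denominators and size $O(Q)$. So along a subsequence,
$$|\ell_{v,j}(x)|_v\le Q^{c_{v,j}+o(1)},\qquad\sum_{v,j}c_{v,j}=-\varepsilon,\tag{6.1}$$
where $c_{p,0}=0$, and $c_{p,j}\le0\le c_{\infty,j}$ for $j\ge1$.

*Slopes.* Let $V$ be the space of rational linear forms in $x$, and let $V_0$ consist of the forms not involving $x_0$. Put
$$\Big|\sum_ja_j\ell_{v,j}\Big|_{v,Q}=\max_j|a_j|_vQ^{c_{v,j}},\qquad\mathcal H_Q(y)=\prod_{v\in S}|y|_{v,Q}.$$

Let $W\ne0$ be a subspace of $V$. Filter $W\otimes\mathbb Q_v$ by its intersections with $\operatorname{span}\{\ell_{v,j}:c_{v,j}\le c\}$, for $c\in\mathbb R$. Choose a basis adapted to this filtration, and call its weights $c_{v,j}(W)$. This basis extends to an adapted basis of $V\otimes\mathbb Q_v$, and changes of adapted basis are block triangular. So on $W$, uniformly in $Q\ge1$, the norm $|\cdot|_{v,Q}$ is equivalent to the diagonal norm with these weights. Put
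$$\mu(W)=\frac1{\dim W}\sum_{v,j}c_{v,j}(W).$$
This takes finitely many values. Let $\mu$ be the least of them, so that $\mu\le\mu(V)<0$.

**Claim.** *$\mathcal H_Q(y)\ge Q^{\mu-o(1)}$, uniformly over nonzero integer forms $y$.*

Otherwise there are $\delta>0$ and a sequence of primitive forms $y$ with $\mathcal H_Q(y)\le Q^{\mu-\delta}$. Let $W$ be a subspace of least dimension containing infinitely many terms, and keep only those terms. If $\dim W=1$, then $\mathcal H_Q(y)\asymp Q^{\mu(W)}$, which is impossible. So $\dim W\ge2$.

By primitivity, each $|y|_{v,Q}$ is at least $Q^{-O(1)}$, and hence also at most $Q^{O(1)}$. Along a subsequence, $|y|_{v,Q}=Q^{r_v+o(1)}$ with $\sum r_v\le\mu-\delta$. The coordinates of $y$ in the adapted bases of $W$ are then at most $Q^{E_{v,j}+o(1)}$, where
$$E_{v,j}=r_v-c_{v,j}(W),\qquad\sum_{v,j}E_{v,j}\le-\delta\dim W.$$
Primitivity also gives $\max_jE_{v,j}\ge0$.

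If $W\subset V_0$, all the adapted bases can be chosen rational. Since $|y|\le Q^{O(1)}$, the classical subspace theorem contradicts the minimality of $W$.

Suppose that $W\not\subset V_0$. Each adapted basis can then be chosen as a rational basis of $W\cap V_0$, together with one form $\ell'_v$ whose $x_0$-coefficient is 1. At a prime, any such form in $W$ will do, and it has the largest weight, namely 0.

At infinity, $\ell'_\infty$ is $\ell_{\infty,0}$ plus a real combination of certain $M_{\infty,j}$. Apply a $\mathbb Q$-linear projection $\mathbb R\to\mathbb Q+\mathcal L_D$ to its coefficients. This fixes $\ell_{\infty,0}$ and preserves all rational subspaces, so the form stays in the same step of the filtration. We may therefore assume that
$$\ell'_\infty=f_0+\sum_{j\ge1}\lambda'_jf_j,\qquad\ell'_p=f_0,$$
where $f_0\in W$, the $f_j$ with $j\ge1$ are a basis of $W\cap V_0$, and $\lambda'_j\in\mathcal L_D$. After rescaling the $f_j$, each $\lambda'_j$ is a logarithm of a rational point on $x^2-Dy^2=1$.

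Write $y=\sum y_jf_j$ and clear a fixed denominator. Up to constant factors, the coordinates of $y$ in the adapted bases are numbers $a_{v,j}(y)$ as in Section 4. Theorem 6, with $\sigma=1$, shows that infinitely many $y$ satisfy either $y_0=0$ or a fixed nontrivial relation $\mathbf y\cdot\gamma=0$. This contradicts the minimality of $W$ and proves the claim.

*Conclusion.* Now choose $W$ with $\mu(W)=\mu$. Consider the lattice of forms $y\in W$ with $S$-integral coefficients and $|y|_{p,Q}\le1$ for all primes $p\in S$. By Minkowski's second theorem, the product of its successive minima for $|\cdot|_{\infty,Q}$ is $\asymp Q^{\mu\dim W}$. Since $\mathcal H_Q$ is unchanged on multiplying by an $S$-unit, the claim shows that each minimum is at least $Q^{\mu-o(1)}$. Hence each is at most $Q^{\mu+o(1)}$.

So $W$ has a basis of $S$-integral forms $y$ that satisfy, by (6.1),
$$\prod_{v\in S}|y(x)|_v\le Q^{\mu+o(1)}<1.$$
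These forms vanish at $x$. Thus all of $W$ vanishes at $x$ for large $Q$.

By the choice of the sequence, $W\cap V_0=0$. So $W$ is spanned by one rational form $f$ with $x_0$-coefficient 1. Its weight at each prime is 0, so its weight at infinity is $\mu<0$. As $c_{\infty,j}\ge0$ for $j\ge1$, this forces $f=\ell_{\infty,0}$. Then all the $\lambda_j$ are rational, hence zero. This contradiction proves Theorem 2. ∎

*Proof of Corollary 3.* Use induction on $n$, and apply Theorem 2 with $M_{v,j}=x_j$. The inequality holds outside a finite set and finitely many hyperplanes. On the finite set the left side is positive, because nonzero elements of $\mathcal L_D$ are irrational. On each hyperplane, eliminate one variable. The coefficients remain in $\mathcal L_D$, and the inequality in $n-1$ variables implies the one required. ∎

## 7. Proof of Theorem 4

We may assume that $\varepsilon$ is small, and we rename it at the end. Write $e(t)=e^{2\pi it}$.

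*Step 1: a Diophantine sum.* The number $\vartheta=\log_B(3/4)$ is irrational for every integer $B\ge2$. Corollary 3 gives $\|h\vartheta\|\gg h^{-2-\varepsilon}$. We deduce that
$$\sum_{h\le U}\|h\vartheta\|^{-1/2}\ll U^{1+\varepsilon}.\tag{7.1}$$
Type 2 is exactly what this requires. The same threshold appears for random walks on the circle in [BB].

Let $q\le U<q'$ be consecutive convergent denominators of $\vartheta$, so that $q'\ll q^{2+\varepsilon}$. Any $q$ consecutive multiples of $\vartheta$ are $1/(2q)$-separated modulo 1. Apart from at most two, they contribute $O(q)$ to the sum. The $O(U/q)$ omitted points are $1/(2q')$-separated from each other and from 0. They contribute $O(\sqrt{q'U/q})\ll U^{1+\varepsilon}$. This proves (7.1).

*Step 2: one stretch of the orbit.* Let $y$ be a uniformly random integer in $[2^j,2^{j+1})$. The parities $\iota_k$ of $T^k(y)$, for $k<j$, are independent fair bits [Te]. For $k\le j/2$ we have $T^k(y)\ge2^{j/2}$, and hence
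$$\log_BT^k(y)=\log_By+\Sigma_k+O(j2^{-j/2}),\qquad\Sigma_k=\sum_{i<k}\log_B(3^{\iota_i}/2).\tag{7.2}$$

For $1\le h\le j$, put $Z_k=e(h\Sigma_k)$ and $\zeta_\iota=e(h\log_B(3^\iota/2))$. Let $\varphi=(\zeta_0+\zeta_1)/2$. Since $e(h\vartheta)\bar\varphi=\varphi$, we have $|1-\varphi|\ge2\|h\vartheta\|$. Also
$$(1-\varphi)\sum_{k<N}Z_k=1-Z_N+\sum_{k<N}Z_k(\zeta_{\iota_k}-\varphi).$$
The last sum is a martingale whose increments have squared modulus $1-|\varphi|^2\le2|1-\varphi|$.

Apply Azuma's inequality to this martingale, to $\sum Z_k(\iota_k-\frac12)$, and to $\sum(\iota_k-\frac12)$. Use also the trivial bound $|\sum Z_k|\le j$, together with $\min(j,a)\le\sqrt{ja}$. Outside an event of probability $O(e^{-j^\varepsilon})$, we obtain for all $N\le j/2$, $1\le h\le j$ and $\iota\in\{0,1\}$,
$$\sum_{k<N}\iota_k=\frac N2+O(j^{1/2+\varepsilon}),\qquad\sum_{k<N,\ \iota_k=\iota}Z_k\ll\frac{j^{1/2+\varepsilon}}{\|h\vartheta\|^{1/2}}.$$
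Call $y$ *good* if these estimates hold.

For good $y$, the Erdős–Turán inequality with (7.1) and (7.2) gives the count in Theorem 4 for all $N\le j/2$, with error $O(j^{1/2+2\varepsilon})$. Moreover,
$$\log_2T^k(y)=j-d_0k+O(j^{1/2+\varepsilon}),\qquad d_0=\tfrac12\log_2(4/3)>0.207.$$
Put $j'=\lfloor0.9j\rfloor$. For large $j$, the orbit of a good $y$ first falls below $2^{j'+1}$ at a time
$$(j-j')/d_0+O(j^{1/2+\varepsilon})\le j/2,$$
and it lands in $[2^{j'},2^{j'+1})$.

*Step 3: joining the stretches.* As in [Ta], we use first passage points. Let $x\in[2^J,2^{J+1})$. Put $j_0=J$ and $j_{r+1}=\lfloor0.9j_r\rfloor$, stopping when $j_r<\sqrt J$. Let $y_r$ be the first iterate of $x$ below $2^{j_r+1}$.

Suppose that $y_0,\dots,y_{r-1}$ are good. Then $y_r=T^k(x)$ with $k\le5J$, and all earlier iterates exceed $2^{j_r}$. If $a$ of these $k$ steps are odd, then
$$x=y_r\,2^k3^{-a}\big(1+O(J2^{-j_r})\big).$$
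There are $O(J^2)$ pairs $(k,a)$. So each value of $y_r$ comes from $O(J^32^{J-j_r})$ such seeds $x$. The proportion of seeds for which some $y_r$ with $j_r\ge\sqrt J$ is not good is therefore
$$\ll J^3\sum_re^{-j_r^\varepsilon}\ll_AJ^{-A}.$$

For every other seed, the stretches join to an initial segment of the orbit of length $N(x)+O(J^{1/2+\varepsilon})$. Their counting errors sum to $O(\sum_rj_r^{1/2+2\varepsilon})=O(J^{1/2+2\varepsilon})$. Any remaining terms up to time $N(x)$ are absorbed in this error. Summing over $J$ and renaming $\varepsilon$ proves Theorem 4. ∎
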